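\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\haus}{\mathscr{H}}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\bPhi}{\boldsymbol{\Phi}}
\newcommand{\cone}{\mathbf{C}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\BV}{BV}

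\begin{document}

\title[The anisotropic strict maximum principle]{Laplacian bounds for the distance function and the strict maximum principle for anisotropic minimal boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider boundaries that minimize an elliptic parametric functional, in arbitrary dimension. They can be singular, and no monotonicity formula is known for them. With a Laplacian bound for the distance function in place of that formula:
\begin{itemize}
\item we prove the strict maximum principle: two nested minimizers cannot touch only at singular points. For the area functional this is a theorem of Moschen and Simon;
\item for even integrands, we extend the Bombieri--Giusti Poincar\'e inequality to anisotropic minimal boundaries, and we obtain a Harnack inequality for the distance between two of them;
\item we deduce that solutions of elliptic least gradient problems with continuous boundary values are continuous in every dimension, and that each side of an anisotropic minimizing cone is foliated by regular minimizers.
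\end{itemize}
The integrand is allowed to depend on the position, and it need not be close to the area.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two smooth connected minimal hypersurfaces that touch without crossing must coincide, by Hopf's maximum principle. Hypersurfaces obtained by minimization, however, may be singular. For the area functional, two classical theorems show that singular points do no harm in this respect:
\begin{itemize}
\item the strict maximum principle of Moschen \cite{Mo} and Simon \cite{Si87}, later extended to stationary varifolds by Ilmanen \cite{Il} and Wickramasekera \cite{Wi}, excludes a contact that takes place only at singular points;
\item the Poincar\'e inequality of Bombieri and Giusti \cite{BG} says that an area minimizing boundary is connected in a quantitative way, across its singular set.
\end{itemize}
The known proofs pass through tangent cones, and therefore through the monotonicity formula.

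That formula is essentially a privilege of the area \cite{All}. Minimizers of other elliptic parametric functionals are regular in $\R^3$, and in $\R^n$ their singular set is $\haus^{n-3}$-negligible \cite{SSA}. Singularities do occur from $n=4$ on \cite{Mor}, and it is not known whether blow-ups are cones. The maximum principle is available when one of the two hypersurfaces is smooth at the contact point, by work of Solomon and White \cite{SW}. When both are singular, the regularity theory only shows that the contact set is small; see for instance \cite{CGN}. Whether it has to be empty has, to the best of our knowledge, remained open. This is the reason why the continuity theorem of Jerrard, Moradifam and Nachman for general least gradient problems \cite{JMN} stops at dimension three.

Here we answer this question. The starting point is an idea from a different setting in which no monotonicity formula is at hand. In their study of minimal boundaries in $\mathrm{RCD}$ spaces, Mondino and Semola \cite{MS}, building on Caffarelli and C\'ordoba \cite{CC}, express minimality as a distributional upper bound for the Laplacian of the distance function. The bound needs no regularity of the boundary: a test function is carried to the boundary along a minimizing segment, and one then cuts along its level sets. We take the distance from \emph{one} minimizer and use it to calibrate \emph{the other}.

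\subsection{The strict maximum principle}

Throughout the paper $n\ge3$, $m:=n-1$, $\Omega\subset\R^n$ is open and $\lambda\in(0,1]$. Closures and boundaries of subsets of $\Omega$ are taken in $\Omega$.

\begin{definition}\label{def:integrand}
A function $\Phi:\Omega\times\R^n\to[0,\infty)$, positively $1$-homogeneous in its second variable $p$, is an \emph{elliptic integrand} if:
\begin{itemize}
\item[(a)] $D_p\Phi$ has $C^{1,1}$ norm at most $1/\lambda$ on $\Omega\times\{1/2\le|p|\le2\}$;
\item[(b)] $\Phi(x,e)\ge\lambda$ and $D_p^2\Phi(x,e)\tau\cdot\tau\ge\lambda|\tau|^2$ whenever $|e|=1$ and $\tau\perp e$.
\end{itemize}
It is \emph{even} if $\Phi(x,-p)=\Phi(x,p)$, and \emph{autonomous} if it does not depend on $x$.
\end{definition}

We fix an elliptic integrand $\Phi$ and a function $h:\Omega\to\R$ with $|h|\le1/\lambda$ and $\Lip(h)\le1/\lambda$. Constants that depend only on $n$ and $\lambda$ are called \emph{structural}. For a set $E$ of locally finite perimeter, with outer normal $\nu_E$, let
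\[
\mathcal F(E;U):=\int_{U\cap\partial^*E}\Phi(x,\nu_E)\di\haus^m-\int_{U\cap E}h\di x .
\]

\begin{definition}
The set $E$ is a \emph{minimizer} in $\Omega$ if $\mathcal F(E;U)\le\mathcal F(G;U)$ whenever $U$ is open and $E\triangle G\Subset U\Subset\Omega$. We always replace a minimizer by the open set of the points that have a neighbourhood contained in it up to a null set. We denote by $\Reg E$ the set of points near which $\partial E$ is a $C^1$ hypersurface.
\end{definition}

\begin{theorem}[Strict maximum principle]\label{thm:main}
Let $E_1\subset E_2$ be minimizers in $\Omega$, and let $x\in\partial E_1\cap\partial E_2$.
\begin{itemize}
\item[(i)] There is a structural $\delta>0$ such that, for all small $r>0$,
\[
\haus^{m}\big(\partial E_1\cap\partial E_2\cap B_r(x)\big)\ge\delta r^{m}.
\]
In particular, nested minimizers with disjoint regular sets have disjoint boundaries.
\item[(ii)] If $\Phi$ is even, then $E_1$ and $E_2$ coincide in a neighbourhood of $x$.
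\end{itemize}
\end{theorem}

The statement is local, so it holds for smooth elliptic integrands on manifolds as well. Moreover, only one of the two sets has to be a minimizer. The other can be any closed set of the following kind; see Theorem~\ref{thm:contact}.

\begin{definition}\label{def:sub}
A relatively closed set $K\subset\Omega$ is a \emph{subsolution} if
\[
L\varphi(y):=\dive\big[D_p\Phi(\cdot,\nabla\varphi)\big](y)\le h(y)
\]
whenever $y\in K$, the function $\varphi$ is $C^2$ near $y$, $\nabla\varphi(y)\ne0$, and $\varphi|_K$ has a local maximum at $y$.
\end{definition}

The closure of a minimizer is a subsolution (Lemma~\ref{lem:sub}). If $\Phi$ is smooth and even and $h=0$, so is the support of any $\Phi$-stationary varifold \cite{SW}.

\subsection{Poincar\'e and Harnack inequalities on minimal boundaries}

Part (ii) of Theorem~\ref{thm:main} comes from a quantitative statement. Given a minimizer $E$, we write $\Sigma=\partial E$, we denote by $\mu$ the restriction of $\haus^m$ to $\Sigma$, and we denote by $\nabla^\Sigma$ the tangential gradient.

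\begin{theorem}\label{thm:poincare}
Assume that $\Phi$ is even. There are structural $\kappa,C,r_1>0$ such that the following hold for every minimizer $E$ in $\Omega$, every $x\in\Sigma$ and every $r\le r_1$ with $B_{\kappa r}(x)\subset\Omega$.
\begin{itemize}
\item[(i)] For every Lipschitz function $f$,
\[
\inf_{c\in\R}\Big(\int_{B_r(x)}|f-c|^{\frac m{m-1}}\di\mu\Big)^{\frac{m-1}m}\le C\int_{B_{\kappa r}(x)}|\nabla^\Sigma f|\di\mu .
\]
\item[(ii)] Let $K\subset\overline E$ be a non-empty subsolution, let $d=\dist(\cdot,K)$ and let $k,\theta>0$. If $\mu(B_r(x)\cap\{d\ge k\})\ge\theta r^m$, then $d\ge c(n,\lambda,\theta)\,k$ on $\Sigma\cap B_r(x)$, where $c(n,\lambda,\theta)>0$.
\end{itemize}
If $\Phi$ is autonomous and $h=0$, the restriction $r\le r_1$ can be dropped.
\end{theorem}

For the area, (i) is the theorem of \cite{BG}. Anisotropic minimal \emph{graphs}, which are smooth and carry a positive Jacobi field, have been the object of several recent Liouville and Bernstein theorems \cite{DMYZ,WWXZ,Ya}. Theorem~\ref{thm:poincare} makes no graphicality assumption.

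\subsection{Least gradient functions and foliations}

A function $u\in\BV_{\rm loc}(\Omega)$ has \emph{least $\Phi$-gradient} if it minimizes $\int\Phi(x,Du)$ among its compactly supported perturbations.

\begin{theorem}\label{thm:lg}
Let $\Omega$ be bounded, with $\R^n\setminus\Omega$ connected, and let $\Phi$ be even. Let $u$ be a bounded function of least $\Phi$-gradient which has an essential limit at every point of the boundary of $\Omega$ in $\R^n$. Then $u$ has a continuous representative in $\Omega$.
\end{theorem}

Continuity was proved in \cite{SWZ} for $\Phi=|p|$, in \cite{JMN} for general integrands when $n\le3$, and in \cite{Zu} for $\Phi=a(x)|p|$ in all dimensions.

\begin{theorem}\label{thm:HS}
Let $\Phi$ be even and autonomous, and let $h=0$. Let $\cone\neq\emptyset,\R^n$ be a minimizer in $\R^n$ which is invariant under dilations. Then there is a minimizer $S$ in $\R^n$ with $\overline S\subset\cone$ such that $\partial S$ is a $C^2$ hypersurface, and every ray from the origin contained in $\cone$ meets $\partial S$ exactly once and transversally. Hence the hypersurfaces $t\,\partial S$, $t>0$, foliate $\cone$.
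\end{theorem}

For the area this is due to Hardt and Simon \cite{HS} when the cone has an isolated singularity, and to Z.~Wang \cite{Wa} in general. Mooney and Yang \cite{MY1,MY2} constructed such foliations for the Lawson cones and suitably designed integrands, and used them to solve the anisotropic Bernstein problem.

\subsection{Outline of the strategy}

Let us argue formally, for the area. Let $E_1\subset E_2$ and let $d$ be the distance from $E_1$, so that $\Delta d\le0$ outside $\overline{E_1}$. Take a function $\psi$ with small slope $\eps$, such that $D=\{d<\psi\}$ is bounded. The region $D\setminus E_2$ lies between $\Sigma_0=D\cap\partial E_2$ and $\Sigma_1=\partial D\setminus E_2$. The divergence theorem and the minimality of $E_2$ give, respectively,
\[
\int_{\Sigma_1}\nabla d\cdot\nu\le\int_{\Sigma_0}\nabla d\cdot\nu ,\qquad \haus^m(\Sigma_0)\le\haus^m(\Sigma_1).
\]
On $\Sigma_1$ we have $1-\nabla d\cdot\nu=O(\eps^2)$. The first inequality therefore shows that $\haus^m(\Sigma_1)\le C\haus^m(\Sigma_0)$, and the two together yield
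\[
\int_{\Sigma_0}|\nabla^\Sigma d|^2\le2\int_{\Sigma_0}(1-\nabla d\cdot\nu)\le2\int_{\Sigma_1}(1-\nabla d\cdot\nu)\le C\eps^2\haus^m(\Sigma_0).
\]
This is a Caccioppoli inequality for $d$ on $\partial E_2$, and it has no error term at the singular set of either boundary. Combined with the Sobolev inequality on $\partial E_2$, it shows that $d$ cannot vanish at a point unless it vanishes on a set of definite measure.

This step does not use a Poincar\'e inequality. We can thus reverse the order followed in \cite{Si87}: the maximum principle comes first, and the Poincar\'e inequality is deduced from it.

\subsection*{Organization of the paper}
\begin{itemize}
\item Section~\ref{sec:prelim} recalls the facts on minimizers and currents that we use.
\item Section~\ref{sec:lap} contains the Laplacian bound for the distance from a subsolution.
\item Section~\ref{sec:smp} proves the Caccioppoli inequality and Theorem~\ref{thm:main}(i).
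\item Section~\ref{sec:poincare} proves Theorem~\ref{thm:poincare} and Theorem~\ref{thm:main}(ii).
\item Section~\ref{sec:appl} proves Theorems~\ref{thm:lg} and~\ref{thm:HS}.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

The material in this section is standard; we prove the three lemmas in the form in which they will be needed. The letter $C$ denotes structural constants that may change from line to line.

\subsection{Elliptic integrands}

By Definition~\ref{def:integrand}(b), the function $p\mapsto\Phi(x,p)-\lambda|p|$ is convex. Hence, for unit vectors $e,\nu$ and for $|q|\le1/2$,
\begin{align}
\Phi(x,\nu)-D_p\Phi(x,e)\cdot\nu&\ge\tfrac\lambda2|\nu-e|^2,\label{eq:lower}\\
\Phi(x,e-q)-D_p\Phi(x,e)\cdot(e-q)&\le C|q|^2.\label{eq:upper}
\end{align}
The second inequality is Taylor's formula, because $D_p\Phi(x,e)\cdot e=\Phi(x,e)$.

For an $\R^n$-valued Radon measure $S$ we set
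\[
\bPhi(S;U):=\int_U\Phi\Big(x,\frac{\di S}{\di|S|}\Big)\di|S|.
\]
This quantity is subadditive in $S$, additive on mutually singular measures, and weakly lower semicontinuous when $U$ is open. We write $T_E:=-D\chi_E$, and we abbreviate $\bPhi(T_E;U)$ to $\bPhi(E;U)$. Recall that
\begin{equation}\label{eq:submod}
\bPhi(E\cup G;U)+\bPhi(E\cap G;U)\le\bPhi(E;U)+\bPhi(G;U).
\end{equation}
If $E$ is a minimizer, then $\Omega\setminus\overline E$ is a minimizer for the integrand $\Phi(x,-p)$ and the function $-h$.

\subsection{Basic properties of minimizers}

We refer to \cite{DM}, and to \cite{Alm,Bo} for (M2).

\begin{itemize}
\item[(M1)] \emph{Density estimates.} There are structural $r_0,\gamma\in(0,1]$ with the following property. If $E$ is a minimizer, then $|T_E|=\mu$ and $\haus^m(\Sigma\setminus\partial^*E)=0$. If $r\le r_0$ and $B_{2r}(x)\subset\Omega$, then $\mu(B_r(x))\le r^m/\gamma$. If in addition $x\in\Sigma$, then
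\[
\mu(B_r(x))\ge\gamma r^m,\qquad|B_r(x)\cap E|\ge\gamma r^n,\qquad|B_r(x)\setminus E|\ge\gamma r^n.
\]
\item[(M2)] \emph{Partial regularity.} The set $\Reg E$ is relatively open in $\Sigma$, and $\mu(\Sigma\setminus\Reg E)=0$.
\item[(M3)] \emph{Compactness.} Let $E_j$ be minimizers in balls exhausting $\R^n$, for data $(\Phi_j,h_j)$ with the same $\lambda$. Assume that $\Phi_j\to\Phi$ and $h_j\to0$ locally uniformly. Then a subsequence converges in $L^1_{\rm loc}$ to a minimizer $E$ for $(\Phi,0)$. Moreover $\partial E_j\to\partial E$ in the Kuratowski sense, and $\bPhi_j(E_j;\cdot)\rightharpoonup\bPhi(E;\cdot)$ as measures.
\end{itemize}

The next lemma approximates $\chi_E$ from above.

\begin{lemma}\label{lem:approx}
Let $E$ be a minimizer and let $U\Subset\Omega$ be open. There are Lipschitz functions $\sigma_j:U\to[0,1]$, each equal to $1$ near $\overline E\cap U$, such that $\sigma_j\to\chi_E$ in $L^1(U)$ and, weakly as measures in $U$,
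\[
-\nabla\sigma_j\di x\rightharpoonup\nu_E\,\mu,\qquad|\nabla\sigma_j|\di x\rightharpoonup\mu,\qquad\Phi(x,-\nabla\sigma_j)\di x\rightharpoonup\Phi(x,\nu_E)\,\mu .
\]
\end{lemma}

\begin{proof}
Let $u_j$ be standard mollifications of $\chi_E$ at scales tending to $0$, so that $|\nabla u_j|\di x\rightharpoonup\mu$. By (M1) there is $a\in(0,1/2)$ such that $u_j\ge2a$ on $\overline E\cap U$ for all large $j$. Set
\[
\sigma_j:=\min\{u_j/a,1\},\qquad\sigma_j':=(u_j-a)^+/(1-a).
\]
Both sequences converge to $\chi_E$ in $L^1(U)$, and $|\nabla u_j|=a|\nabla\sigma_j|+(1-a)|\nabla\sigma_j'|$. Lower semicontinuity of the total variation applies to each of the two summands, and this forces $|\nabla\sigma_j|\di x\rightharpoonup\mu$. The first convergence follows, and the third is then Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP}.
\end{proof}

\subsection{Currents and the Sobolev inequality}

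We identify $\R^n$-valued measures with $m$-currents of locally finite mass by Hodge duality, so that the boundary operator $\partial$ becomes the distributional curl. A \emph{cycle} is a current with $\partial S=0$. From \cite{Fe,Si83} we use the Federer--Fleming compactness theorem, the constancy theorem, and the following facts.

\begin{itemize}
\item[(C1)] If $f$ is Lipschitz, then $\partial(fT_E)=(\nabla^\Sigma f\wedge\nu_E)\,\mu$. For every open $U\subset\Omega$,
\[
\int_\R\big|\partial(\chi_{\{f>t\}}T_E)\big|(U)\di t=\int_U|\nabla^\Sigma f|\di\mu .
\]
\item[(C2)] Every integer rectifiable $m$-cycle in $\R^n$ equals $-Dg$ for an integer valued $g\in\BV_{\rm loc}(\R^n)$.
\item[(C3)] If $R$ is an integral $m$-current supported in a closed ball, there is an integral current $S$ supported in the same ball such that $\partial S=\partial R$ and $|S|(\R^n)\le C\big(|\partial R|(\R^n)\big)^{m/(m-1)}$.
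\end{itemize}

\begin{lemma}\label{lem:integer}
Let $E$ be a minimizer, let $U\Subset\Omega$ be open, and let $g\in\BV$ be integer valued with compact support in $U$. Then
\[
\bPhi(T_E;U)\le\bPhi(T_E-Dg;U)+\|h\|_\infty\|g\|_{L^1}.
\]
\end{lemma}

\begin{proof}
Compare $E$ with $G=\{\chi_E+g\ge1\}$. We have $E\triangle G\subset\{g\ne0\}$, and the coarea formula gives $\bPhi(G;U)\le\bPhi(T_E-Dg;U)$.
\end{proof}

The Sobolev inequality follows by the classical argument, which is the one used in \cite{BG} for the area.

\begin{lemma}\label{lem:sobolev}
After decreasing the structural constant $r_0$, the following holds. If $E$ is a minimizer, $r\le r_0$, $B_{2r}(x)\subset\Omega$, and $f\ge0$ is Lipschitz and vanishes outside $B_r(x)$, then
\[
\|f\|_{L^{m/(m-1)}(\mu)}\le C\int|\nabla^\Sigma f|\di\mu .
\]
\end{lemma}

\begin{proof}
For a.e.\ $t>0$, the current $R=\chi_{\{f>t\}}T_E$ is integral. Let $S$ be given by (C3). By (C2), $S-R=-Dg$, where $g$ is integer valued and vanishes outside $\overline{B_r(x)}$. Writing $\|\cdot\|$ for the total mass, we have $\|g\|_{L^1}\le Cr(\|S\|+\|R\|)$.

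Now $T_E-Dg=(T_E-R)+S$, and $T_E-R$ and $R$ are mutually singular. Lemma~\ref{lem:integer} therefore gives
\[
\lambda\|R\|\le\lambda^{-1}\|S\|+Cr\big(\|S\|+\|R\|\big).
\]
If $r_0$ is small we obtain $\mu(\{f>t\})^{(m-1)/m}\le C\|\partial R\|$. We conclude by integrating in $t$, using Minkowski's inequality and (C1).
\end{proof}

\section{Laplacian bounds for the distance function}\label{sec:lap}

This section adapts the scheme of \cite{CC,MS} to elliptic integrands. We first cut a minimizer along the level sets of a test function.

\begin{lemma}\label{lem:sub}
If $E$ is a minimizer, then $\overline E$ is a subsolution.
\end{lemma}

\begin{proof}
Let $y$ and $\varphi$ be as in Definition~\ref{def:sub}, with $\varphi(y)=0$, and suppose that $L\varphi(y)>h(y)$. After subtracting $|\cdot-y|^4$ from $\varphi$, we find a ball $B\Subset\Omega$ centred at $y$ on which $\nabla\varphi\ne0$ and $L\varphi>h$, and such that $\varphi<0$ on $(\overline E\cap\overline B)\setminus\{y\}$. For small $t>0$, the set $G=E\cap B\cap\{\varphi>-t\}$ has positive measure and $G\Subset B$. Let
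\[
I_0=\int_{B\cap\{\varphi>-t\}}\Phi(x,\nu_E)\di\mu,\qquad I_1=\int_{B\cap E\cap\{\varphi=-t\}}\Phi\Big(x,\frac{\nabla\varphi}{|\nabla\varphi|}\Big)\di\haus^m.
\]
For a.e.\ such $t$, the Gauss--Green formula for the $C^1$ field $D_p\Phi(x,\nabla\varphi)$ and \eqref{eq:lower} give $\int_GL\varphi\le I_0-I_1$. Comparing $E$ with $E\setminus G$ gives $I_0-I_1\le\int_Gh$. This contradicts $L\varphi>h$.
\end{proof}

We next carry the inequality from $K$ to its distance function. In \cite{MS} the two ends of a minimizing segment are related by a coupling of heat kernels. Here that role is played by a linear map which matches the two elliptic operators, a device that goes back to Ishii and Lions \cite{IL}.

\begin{theorem}\label{thm:lap}
Let $K$ be a non-empty subsolution, let $d=\dist(\cdot,K)$ and let $\xi:=D_p\Phi(x,\nabla d)$. Then, in the sense of distributions,
\[
\dive\xi\le h+Cd\qquad\text{on }\ W:=\{x\in\Omega:0<d(x)<\dist(x,\R^n\setminus\Omega)\}.
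\]
\end{theorem}

\begin{proof}
Write $A=D_p^2\Phi$ and $b=\sum_i\partial_{x_i}\partial_{p_i}\Phi$, so that $L\varphi=\tr\big(A(x,\nabla\varphi)D^2\varphi\big)+b(x,\nabla\varphi)$. On $W$ the function $d$ is locally semiconcave, and $|\nabla d|=1$ a.e. Hence $\nabla d\in\BV_{\rm loc}(W;\R^n)$, and the singular part of $D^2d$ is a measure with values in the negative semidefinite symmetric matrices.

\medskip
\textbf{Step 1.} The inequality almost everywhere.

By Alexandrov's theorem, at a.e.\ $x_0\in W$ the function $d$ has a second order expansion whose Hessian $M$ is the density of the absolutely continuous part of $D^2d$. Let $t=d(x_0)$ and $e=\nabla d(x_0)$. Then $y_0=x_0-te$ belongs to $K$. For $\eta>0$, the polynomial
\[
q(x)=t+e\cdot(x-x_0)+\tfrac12(M-\eta I)(x-x_0)\cdot(x-x_0)
\]
lies below $d$ near $x_0$.

The matrices $A_0=A(x_0,e)$ and $A_1=A(y_0,e)$ vanish on $e$, are at least $\lambda$ on $e^\perp$, and satisfy $|A_0-A_1|\le Ct$. Therefore
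\[
P:=(A_0+e\otimes e)^{1/2}(A_1+e\otimes e)^{-1/2}
\]
satisfies $PA_1P^{\mathsf T}=A_0$ and $|P-I|\le Ct$. Define
\[
X(y):=x_0+P(y-y_0),\qquad\varphi(y):=q(X(y))-|X(y)-y|.
\]
For $y\in K$ near $y_0$ we have $q(X(y))\le d(X(y))\le|X(y)-y|$. Thus $\varphi\le0$ on $K$ near $y_0$, while $\varphi(y_0)=0$. Moreover $\nabla\varphi(y_0)=e$ and
\[
D^2\varphi(y_0)=P^{\mathsf T}(M-\eta I)P-t^{-1}(P-I)^{\mathsf T}(I-e\otimes e)(P-I).
\]
Since $K$ is a subsolution, $\tr\big(A_0(M-\eta I)\big)-Ct+b(y_0,e)\le h(y_0)$. We let $\eta\to0$ and use that $b$ and $h$ are Lipschitz. This gives
\begin{equation}\label{eq:ae}
\tr\big(A(x_0,e)M\big)+b(x_0,e)\le h(x_0)+Cd(x_0).
\end{equation}

\textbf{Step 2.} The singular part.

The approximate limits and the traces of $\nabla d$ are unit vectors, so we may apply the chain rule in $\BV$ \cite[Theorem 3.96]{AFP} to $\xi$. The absolutely continuous part of $\dive\xi$ is the left hand side of \eqref{eq:ae}. The Cantor part is $\tr(A\,D^c\nabla d)$, which is non-positive because $A\ge0$. On the jump set, with normal $\omega$, the traces of $\nabla d$ satisfy $e^+-e^-=-a\omega$ for some $a>0$. The density of the jump part is therefore
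\[
-a^{-1}\big(D_p\Phi(x,e^+)-D_p\Phi(x,e^-)\big)\cdot(e^+-e^-),
\]
which is non-positive by convexity.
\end{proof}

\section{The strict maximum principle}\label{sec:smp}

In this section $E$ is a minimizer, $K\subset\overline E$ is a non-empty subsolution and $d=\dist(\cdot,K)$. The integrand need not be even.

\subsection{A Caccioppoli inequality for the distance}

The following estimate is the rigorous form of the computation in the introduction, averaged over the sets $\{d<\psi-s\}$.

\begin{proposition}\label{prop:cacc}
There is a structural $\eps_0\in(0,1/2)$ with the following property. Let $0<\eps\le\eps_0$ and let $\psi:\R^n\to\R$ satisfy $\Lip(\psi)\le\eps$ and $\psi\le\eps$. Assume that $\{\psi\ge0\}$ is a compact subset of $\Omega$, whose distance from $\R^n\setminus\Omega$ is larger than $\sup\psi$. Then $\zeta:=(\psi-d)^+$ satisfies
\begin{equation}\label{eq:cacc}
\int\zeta\,|\nabla^\Sigma d|^2\di\mu\le C\eps^2\int\zeta\di\mu .
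\end{equation}
\end{proposition}

\begin{proof}
Let $\xi$ and $W$ be as in Theorem~\ref{thm:lap}, and set
\[
V:=\{\zeta>0\}\setminus\overline E,\qquad Y:=\int\zeta\,\Phi(x,\nu_E)\di\mu,\qquad Q:=\int\zeta\,|\nabla^\Sigma d|^2\di\mu .
\]
On $V$ we have $0<d\le\eps$ and $\zeta\le\eps$, and $-\nabla\zeta=\nabla d-\nabla\psi$ a.e.

\medskip
\textbf{Step 1.} Use of the minimality of $E$.

For a.e.\ $s>0$, the open set $D_s=\{\zeta>s\}\Subset\Omega$ has finite perimeter and $\mu(\{\zeta=s\})=0$. Comparing $E$ with $E\cup D_s$, we get
\[
\int_{D_s}\Phi(x,\nu_E)\di\mu\le\int_{\partial^*D_s\setminus\overline E}\Phi(x,\nu_{D_s})\di\haus^m-\int_{D_s\setminus E}h\di x .
\]
We integrate in $s$ and apply the coarea formula. Since $|\Sigma|=0$, the result is
\begin{equation}\label{eq:min}
Y\le\int_V\Phi(x,\nabla d-\nabla\psi)\di x-\int_Vh\zeta\di x .
\end{equation}

\textbf{Step 2.} A lower semicontinuity estimate.

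Let $\sigma_j$ be given by Lemma~\ref{lem:approx} in a neighbourhood of $\{\psi\ge0\}$. Write $-\nabla\sigma_j\di x=\nu_j\mu_j$, where $\mu_j=|\nabla\sigma_j|\di x$ and $|\nu_j|=1$. Note that $\mu_j$ is concentrated on $\{d>0\}$. We claim that
\begin{equation}\label{eq:lsc}
Q\le\liminf_{j\to\infty}\int\zeta\,|\nu_j-\nabla d|^2\di\mu_j .
\end{equation}
Since $d$ is continuous, $d\,\nu_j\mu_j\rightharpoonup d\,T_E$. Taking the curl and using (C1), we find
\[
(\nabla d\wedge\nu_j)\,\mu_j\rightharpoonup(\nabla^\Sigma d\wedge\nu_E)\,\mu .
\]
This holds in the sense of distributions, hence as measures, because the masses are locally bounded. For every continuous field $\alpha$ of $2$-vectors,
\[
|\nu_j-\nabla d|^2\ge|\nabla d\wedge\nu_j|^2\ge2\alpha\cdot(\nabla d\wedge\nu_j)-|\alpha|^2.
\]
So the right hand side of \eqref{eq:lsc} is at least $\int\zeta\big(2\alpha\cdot(\nabla^\Sigma d\wedge\nu_E)-|\alpha|^2\big)\di\mu$. The supremum of this expression over $\alpha$ is $Q$, which proves the claim.

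By \eqref{eq:lower}, \eqref{eq:lsc} and Lemma~\ref{lem:approx}, it follows that
\begin{equation}\label{eq:flux}
\limsup_{j\to\infty}\int\zeta\,\xi\cdot\nu_j\di\mu_j\le Y-\frac\lambda2Q .
\end{equation}

\textbf{Step 3.} Use of the Laplacian bound.

The function $(1-\sigma_j)\zeta$ is Lipschitz and non-negative. It has compact support in $W$, because $\sigma_j=1$ near $\overline E\supset K$ and $d\le\sup\psi$ on the support of $\zeta$. By Theorem~\ref{thm:lap},
\[
-\int(1-\sigma_j)\,\xi\cdot\nabla\zeta\di x\le\int\zeta\,\xi\cdot\nu_j\di\mu_j+\int(h+Cd)(1-\sigma_j)\zeta\di x .
\]
Letting $j\to\infty$ and using \eqref{eq:flux}, we obtain
\begin{equation}\label{eq:gg}
\int_V\xi\cdot(\nabla d-\nabla\psi)\di x+\frac\lambda2Q\le Y+\int_Vh\zeta\di x+C\eps^2|V| .
\end{equation}

\textbf{Step 4.} Conclusion.

When we add \eqref{eq:min} and \eqref{eq:gg}, the terms containing $Y$ and $h$ cancel. By \eqref{eq:upper} we are left with $Q\le C\eps^2|V|$. On the other hand, $\xi\cdot(\nabla d-\nabla\psi)\ge\lambda-C\eps$ a.e.\ on $V$, so \eqref{eq:gg} alone gives $(\lambda-C\eps)|V|\le Y$. If $\eps_0$ is small, then $|V|\le C\int\zeta\di\mu$, and \eqref{eq:cacc} follows.
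\end{proof}

\begin{corollary}\label{cor:energy}
If $2r\le r_0$, $B_{4r}(x)\subset\Omega$ and $0<k\le\eps_0r/2$, then
\[
\int_{B_r(x)\cap\{d<k\}}|\nabla^\Sigma d|^2\di\mu\le Ck^2r^{m-2}.
\]
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:cacc} with $\psi=2k(2-|\cdot-x|/r)$ and $\eps=2k/r$. Then $\zeta\ge k$ on $B_r(x)\cap\{d<k\}$, and $\int\zeta\di\mu\le Ckr^m$ by (M1).
\end{proof}

\subsection{The contact set}

We now run De Giorgi's argument, in the form due to Stampacchia \cite{St}.

\begin{proposition}\label{prop:degiorgi}
There is a structural $\delta>0$ such that, if $r\le r_0$, $B_{2r}(x)\subset\Omega$ and $0<k\le\eps_0r$, then
\[
\mu\big(B_r(x)\cap\{d<k\}\big)\le\delta r^m\quad\Longrightarrow\quad d\ge k/4\ \text{ on }\Sigma\cap B_{r/2}(x).
\]
\end{proposition}

\begin{proof}
Let $\psi=k(1-|\cdot-x|/r)$, $\eps=k/r$ and $w=\psi-d$. For $s\ge0$ set
\[
v_s=(w-s)^+,\qquad a(s)=\mu(\{w>s\}),\qquad J(s)=\int v_s\di\mu .
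\]
Proposition~\ref{prop:cacc}, applied to $\psi-s$, gives $\int v_s|\nabla^\Sigma w|^2\di\mu\le C\eps^2J(s)$. By the Cauchy--Schwarz inequality, $\int|\nabla^\Sigma(v_s^2)|\di\mu\le C\eps J(s)$. H\"older's inequality and Lemma~\ref{lem:sobolev} then yield
\[
J(s)^2\le a(s)\int v_s^2\di\mu\le a(s)^{1+\frac1m}\|v_s^2\|_{L^{m/(m-1)}(\mu)}\le C\eps\,a(s)^{1+\frac1m}J(s).
\]
Hence $J\le C\eps\,a^{1+1/m}$. Since $J'=-a$ a.e., the function $J^{1/(m+1)}$ decreases at a rate at least $(C\eps)^{-m/(m+1)}/(m+1)$ for as long as it is positive. As $w$ is continuous and $\Sigma$ is the support of $\mu$, we get
\[
\sup_\Sigma w\le C\eps^{\frac m{m+1}}J(0)^{\frac1{m+1}}\le C\eps\,a(0)^{\frac1m}\le Ck\delta^{\frac1m}.
\]
In the last step we used that $\{w>0\}\subset B_r(x)\cap\{d<k\}$. Choose $\delta$ so that the right hand side is at most $k/4$. Since $\psi\ge k/2$ on $B_{r/2}(x)$, the conclusion follows.
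\end{proof}

\begin{theorem}\label{thm:contact}
Let $E$ be a minimizer, let $K\subset\overline E$ be a subsolution and let $Z=K\cap\partial E$. Then:
\begin{itemize}
\item[(i)] $\mu(Z\cap B_r(x))\ge\delta r^m$ whenever $x\in Z$, $r\le r_0$ and $B_{2r}(x)\subset\Omega$;
\item[(ii)] $\chi_ZT_E$ is a cycle in $\Omega$;
\item[(iii)] $Z$ is the closure of a union of connected components of $\Reg E$.
\end{itemize}
\end{theorem}

\begin{proof}
We may assume that $K\ne\emptyset$. If $x\in Z$ then $d(x)=0$, so Proposition~\ref{prop:degiorgi} gives $\mu(B_r(x)\cap\{d<k\})>\delta r^m$ for all small $k>0$. Letting $k\to0$ proves (i).

The functions $f_k=(1-d/k)^+$ converge to $\chi_Z$ on $\Sigma$ as $k\to0$, and $\nabla^\Sigma d=0$ $\mu$-a.e.\ on $Z$. By (C1) and Corollary~\ref{cor:energy}, on every small ball $B=B_r(x)$,
\[
|\partial(f_kT_E)|(B)=\frac1k\int_{B\cap\{0<d<k\}}|\nabla^\Sigma d|\di\mu\le Cr^{\frac m2-1}\mu\big(B\cap\{0<d<k\}\big)^{\frac12}\longrightarrow0 .
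\]
This proves (ii).

By (ii) and the constancy theorem, $\chi_Z$ is $\mu$-a.e.\ constant on each component $\Gamma$ of $\Reg E$. If the constant is $1$, then $\Gamma\subset Z$, because $Z$ is closed. If it is $0$, then $\Gamma\cap Z=\emptyset$ by (i). Finally, $Z\cap\Reg E$ is dense in $Z$ by (i) and (M2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
By Lemma~\ref{lem:sub} we can apply Theorem~\ref{thm:contact} with $E=E_2$ and $K=\overline{E_1}$. In this case $Z=\partial E_1\cap\partial E_2$. By (M2), $\haus^m$-a.e.\ point of $Z$ is regular for both sets.
\end{proof}

\section{Poincar\'e and Harnack inequalities}\label{sec:poincare}

In this section $\Phi$ is even. We follow the compactness scheme of \cite{BG}, with the maximum principle taking the place of the analysis of minimal cones.

\subsection{Connectedness of entire minimizers}

\begin{lemma}\label{lem:connected}
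Let $\Phi$ be even and autonomous, let $h=0$, and let $E$ be a minimizer in $\R^n$. Then $E$ and $\R^n\setminus\overline E$ are connected.
\end{lemma}

\begin{proof}
As $\Phi$ is even, $\R^n\setminus\overline E$ is also a minimizer, so it is enough to consider $E$. Suppose that $E$ is the disjoint union of two non-empty open sets $E_1$ and $E_2$.

\medskip
\textbf{Step 1.} Both pieces are minimizers.

We have $\partial E_i\subset\partial E$, so $E_i$ has locally finite perimeter. The set $E$ has density $1$ at every point of $\partial^*E_1\cap\partial^*E_2$, so this intersection is empty by (M1). Hence $\bPhi(E;\cdot)=\bPhi(E_1;\cdot)+\bPhi(E_2;\cdot)$. If $G\triangle E_1\Subset U$, then Lemma~\ref{lem:integer} with $g=\chi_G-\chi_{E_1}$ gives
\[
\bPhi(E_1;U)+\bPhi(E_2;U)\le\bPhi(T_G+T_{E_2};U)\le\bPhi(G;U)+\bPhi(E_2;U).
\]
Thus $E_1$ is a minimizer, and so is $E_2$. Both have non-empty boundary.

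\medskip
\textbf{Step 2.} Blow-down.

By (M3), along a sequence $t_j\to0$ the sets $t_jE$, $t_jE_1$ and $t_jE_2$ converge to minimizers $F$, $F_1$ and $F_2$. The sets $F_1$ and $F_2$ are disjoint, their union is $F$ up to a null set, and $0\in\partial F_1\cap\partial F_2$.

Apply Theorem~\ref{thm:main}(i) to the minimizers $F_1\subset\R^n\setminus\overline{F_2}$. It shows that $\haus^m(\partial F_1\cap\partial F_2)>0$, so there is a point $z\in\partial^*F_1\cap\partial^*F_2$. The set $F$ has density $1$ at $z$. By (M1), some ball $B$ centred at $z$ is compactly contained in $F$. By (M3), $B\subset t_jE$ for large $j$. Being connected, $B$ lies in $t_jE_1$ or in $t_jE_2$. Hence one of $F_1$, $F_2$ has density $1$ at $z$, whereas both have density $1/2$ there.
\end{proof}

\begin{lemma}\label{lem:big}
For every $\theta>0$ there is $N=N(n,\lambda,\theta)\ge2$ with the following property. Let $E$ be a minimizer, let $x\in\Sigma$ and $\rho\le N^{-2}$, and assume that $B_{N\rho}(x)\subset\Omega$. If a Borel set $A$ satisfies
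\[
\mu(B_\rho(x)\cap A)\ge\theta\rho^m\qquad\text{and}\qquad\mu(B_\rho(x)\setminus A)\ge\theta\rho^m,
\]
then $|\partial(\chi_AT_E)|(B_{N\rho}(x))\ge\rho^{m-1}/N$.
\end{lemma}

\begin{proof}
Suppose that the statement fails for each $N=j$, and rescale $B_\rho(x)$ to $B_1=B_1(0)$. We obtain minimizers $E_j$ in $B_j$ for data $(\Phi_j,h_j)$, and Borel sets $A_j$. The currents $T_j'=\chi_{A_j}T_{E_j}$ and $T_j''=T_{E_j}-T_j'$ have mass at least $\theta$ in $B_1$, and $|\partial T_j'|(B_j)\le1/j$.

Along a subsequence, $h_j\to0$ and $\Phi_j$ converges to an even autonomous elliptic integrand $\Phi$. By (M3), $E_j$ converges to a minimizer $E$ in $\R^n$. By the Federer--Fleming theorem, $T_j'$ converges to an integer rectifiable cycle $T'$, which is supported in $\partial E$. By (C2), $T'=-Dg$ with $g$ integer valued. Lemma~\ref{lem:connected} shows that $g$ is constant on $E$ and on $\R^n\setminus\overline E$. Hence $T_j'\rightharpoonup aT_E$ and $T_j''\rightharpoonup(1-a)T_E$ for some integer $a$.

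Exchanging the two sequences if necessary, we may assume that $a\ge1$. Choose $s>1$ with $|T_E|(\partial B_s)=0$. By lower semicontinuity and (M3),
\[
\liminf_{j\to\infty}\bPhi_j(T_j';B_s)\ge\bPhi(T_E;B_s)=\lim_{j\to\infty}\big(\bPhi_j(T_j';B_s)+\bPhi_j(T_j'';B_s)\big).
\]
This contradicts $\bPhi_j(T_j'';B_s)\ge\lambda\theta$.
\end{proof}

\subsection{Proof of the main estimates}

\begin{proof}[Proof of Theorem~\ref{thm:poincare}]
The last assertion of the theorem follows from the others by scaling. In what follows $r_1$ is so small, and $\kappa$ so large, that (M1) and the previous results apply to all the balls that occur.

\medskip
\textbf{Step 1.} A relative isoperimetric inequality.

Let $\theta_0=\gamma^22^{-m-1}$, let $N$ be given by Lemma~\ref{lem:big} for $\theta=\gamma\theta_0$, and let $\kappa_0=3N$. We claim that, if $A$ is a Borel set with $\mu(A\cap B_r(x))\le\frac12\mu(B_r(x))$, then
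\begin{equation}\label{eq:reliso}
\mu(A\cap B_r(x))^{\frac{m-1}m}\le C\,|\partial(\chi_AT_E)|(B_{\kappa_0r}(x)).
\end{equation}
For $\mu$-a.e.\ $y\in A\cap B_r(x)$, the ratio $\beta(\rho)=\mu(B_\rho(y)\setminus A)/\mu(B_\rho(y))$ tends to $0$ as $\rho\to0$. By (M1), $\beta(2r)\ge\theta_0$. Let $\rho$ be the smallest of the radii $2^{1-i}r$, $i\ge0$, for which $\beta(\rho)\ge\theta_0$. Then $\beta(\rho/2)<1/2$, and by (M1) both $B_\rho(y)\cap A$ and $B_\rho(y)\setminus A$ have measure at least $\gamma\theta_0\rho^m$. So Lemma~\ref{lem:big} applies to $B_\rho(y)$.

By Vitali's lemma we select disjoint balls $B_{N\rho_i}(y_i)\subset B_{\kappa_0r}(x)$ whose fivefold enlargements cover $\mu$-almost all of $A\cap B_r(x)$. Then
\[
\mu(A\cap B_r(x))^{\frac{m-1}m}\le C\Big(\sum_i\rho_i^m\Big)^{\frac{m-1}m}\le C\sum_i\rho_i^{m-1}\le C\,|\partial(\chi_AT_E)|(B_{\kappa_0r}(x)).
\]

\textbf{Step 2.} Proof of (i).

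Let $c$ be a median of $f$ on $B_r(x)$ with respect to $\mu$. Apply \eqref{eq:reliso} to $\{f>t\}$ for $t>c$ and to $\{f<t\}$ for $t<c$, and integrate in $t$. Minkowski's inequality and (C1) give (i), with $\kappa_0$ in place of $\kappa$.

\medskip
\textbf{Step 3.} Proof of (ii).

If $k>4r$, then $d\ge k/2$ on $B_r(x)$, because $d$ is $1$-Lipschitz. Assume that $k\le4r$, and set
\[
k_j=2^{-j-3}\eps_0k,\qquad A_j=B_{2\kappa_0r}(x)\cap\{k_{j+1}<d<k_j\}.
\]
The sets $A_j$ are disjoint. Given an integer $\ell\ge1$, there is therefore $j\in\{1,\dots,\ell\}$ such that $\mu(A_j)\le Cr^m/\ell$.

Let $f=\min\{1,(k_j-d)^+/k_{j+1}\}$ and $\alpha=\mu(B_{2r}(x)\cap\{d\le k_{j+1}\})$. Inside $B_{2r}(x)$, the function $f$ equals $1$ on a set of measure $\alpha$, and vanishes on a set of measure at least $\theta r^m$. By Step 2 on $B_{2r}(x)$ and Corollary~\ref{cor:energy},
\[
\min\{\alpha,\theta r^m\}^{\frac{m-1}m}\le\frac C{k_j}\int_{A_j}|\nabla^\Sigma d|\di\mu\le Cr^{\frac m2-1}\mu(A_j)^{\frac12}\le\frac{Cr^{m-1}}{\sqrt\ell}.
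\]
For $\ell=\ell(n,\lambda,\theta)$ large enough, this implies $\alpha\le\delta r^m$. Proposition~\ref{prop:degiorgi} on $B_{2r}(x)$ then gives $d\ge k_{\ell+1}/4$ on $\Sigma\cap B_r(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Apply Theorem~\ref{thm:poincare}(ii) with $E=E_2$, $K=\overline{E_1}$ and $r$ small. Since $d(x)=0$, the set $B_r(x)\cap\{d\ge k\}$ is $\mu$-negligible for every $k>0$. Hence $\partial E_2\cap B_r(x)\subset\partial E_1$. The same argument for the complements gives the opposite inclusion.

Nested sets have the same normal at their common reduced boundary points. Thus $D\chi_{E_1}=D\chi_{E_2}$ in $B_r(x)$, and $\chi_{E_2}-\chi_{E_1}$ is a.e.\ constant there. The constant is $0$, because $E_1\cap B_r(x)\ne\emptyset$.
\end{proof}

\begin{remark}
Evenness is used only in Lemma~\ref{lem:connected}, to compare two sheets with opposite orientations. We do not know whether Theorem~\ref{thm:main}(ii) and Theorem~\ref{thm:poincare} hold without it.
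\end{remark}

\section{Applications}\label{sec:appl}

In this section $\Phi$ is even and $h=0$.

\subsection{Continuity of least gradient functions}

As in \cite{SWZ,JMN}, the point is to separate the level sets.

\begin{proof}[Proof of Theorem~\ref{thm:lg}]
The superlevel sets $\{u>t\}$ of a function of least $\Phi$-gradient are minimizers; see \cite{BDG,JMN}. Let $E_t$ be their open representatives. Fix $s<t$ and let $Z=\overline{E_t}\cap\partial E_s$. Every ball centred on $Z$ meets both $\{u>t\}$ and $\{u\le s\}$ in sets of positive measure. By the assumption on the boundary values, $Z$ is a compact subset of $\Omega$.

Suppose that $Z\ne\emptyset$. By Lemma~\ref{lem:sub} and Theorem~\ref{thm:contact}, $\chi_ZT_{E_s}$ is a non-zero cycle in $\R^n$ with compact support. By (C2) it equals $Dg$, where $g$ is integer valued and vanishes on the unbounded component of $\R^n\setminus Z$. This component contains the connected set $\R^n\setminus\Omega$, so $g$ has compact support in $\Omega$. But $T_{E_s}-Dg=(1-\chi_Z)T_{E_s}$ has strictly less energy than $T_{E_s}$, which contradicts Lemma~\ref{lem:integer}.

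Hence $\overline{E_t}\subset E_s$ whenever $s<t$. The function $\tilde u(x)=\sup\{t:x\in E_t\}$ agrees with $u$ almost everywhere. For every $t$, the set $\{\tilde u>t\}=\bigcup_{s>t}E_s$ is open and the set $\{\tilde u\ge t\}=\bigcap_{s<t}\overline{E_s}$ is closed. So $\tilde u$ is continuous.
\end{proof}

\subsection{Foliations near minimizing cones}

As in \cite{HS,Wa}, we blow up one-sided perturbations of the cone and compare the limit with its dilations.

\begin{proof}[Proof of Theorem~\ref{thm:HS}]
Balls without a specified centre are centred at the origin. Let
\[
G=\{x:\dist(x,\R^n\setminus\cone)>1\}.
\]
Then $tG\subset G$ for $t\ge1$, and $tG$ increases to $\cone$ as $t\downarrow0$. By homogeneity and the coarea formula, $G$ has locally finite perimeter.

\medskip
\textbf{Step 1.} Star-shaped minimizers.

We first claim that, for $U$ open and bounded,
\begin{equation}\label{eq:outer}
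\bPhi(A\cap G;U)\le\bPhi(A;U)\qquad\text{whenever }A\setminus G\Subset U .
\end{equation}
By \eqref{eq:submod} and minimality, this holds with any translate $\cone+a$ in place of $G$. If $(a_i)$ is dense in $B_1$, then $G=\bigcap_i(\cone+a_i)$ up to a null set. So \eqref{eq:outer} follows by iteration and lower semicontinuity.

For $R>1$, minimize $\bPhi(A;B_{2R})$ among the sets $A\subset G$ that agree with $G$ outside $\overline{B_R}$. Let $E_R$ be a solution with the largest volume in $B_R$. By \eqref{eq:outer}, $E_R$ is a minimizer in $B_R$.

Let $t\ge1$ and $U=B_{2tR}$. The set $tE_R\cap E_R$ is admissible for the dilated problem, which is solved by $tE_R$. Hence $\bPhi(tE_R\cap E_R;U)\ge\bPhi(tE_R;U)$, and \eqref{eq:submod} gives $\bPhi(tE_R\cup E_R;U)\le\bPhi(E_R;U)$. The set $tE_R\cup E_R$ is admissible for the original problem. By the maximality of the volume, $tE_R\subset E_R$ up to a null set.

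\medskip
\textbf{Step 2.} Passage to the limit.

Let $R\to\infty$ along a sequence. Apply \eqref{eq:outer}, rescaled by $1/R$, to $A=(G/R)\cup(\cone\cap B_s)$. For a.e.\ $s\in(1,2)$ this gives
\[
\bPhi(E_R/R;B_s)\le\bPhi(G/R;B_s)\le\bPhi(\cone;B_s)+C\haus^m\big((\cone\setminus(G/R))\cap\partial B_s\big),
\]
and the last term tends to $0$. A subsequence of $E_R/R$ therefore converges in $L^1_{\rm loc}$ to a set $E'\subset\cone$ which agrees with $\cone$ outside $\overline{B_1}$ and satisfies $\bPhi(E';B_s)\le\bPhi(\cone;B_s)$. So $E'$ is a minimizer in $\R^n$.

The set $\partial E'\cap\partial\cone$ is closed and non-empty, and it is open in $\partial\cone$ by Theorem~\ref{thm:main}(ii). Since $\partial\cone$ is connected, $0\in\partial E'$. It follows that the essential distance $\rho_R\ge1$ from the origin to $E_R$ satisfies $\rho_R/R\to0$. By (M3), a subsequence of $E_R/\rho_R$ converges to a minimizer $S$ in $\R^n$ such that
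\[
S\subset\cone,\qquad\dist(0,S)=1,\qquad tS\subset S\quad\text{for all }t\ge1.
\]

\textbf{Step 3.} Regularity of $\partial S$.

Since $S$ is not a cone, $x\cdot D\chi_S$ is not identically zero. By (M2) there is $x_0\in\Reg S$ with $x_0\cdot\nu_S(x_0)\ne0$, and this number is negative because $tS\subset S$ for $t\ge1$. Hence there are $c>0$ and $t_0>1$ such that $\dist(x,tS)\ge c(t-1)$ for all $t\in(1,t_0)$ and all $x$ in a fixed neighbourhood of $x_0$ in $\partial S$.

Apply Theorem~\ref{thm:poincare}(ii) with $E=S$ and $K=t\overline S$ on large balls centred at $x_0$. For every $\rho>0$ we find $c_\rho>0$ such that
\[
\dist(x,tS)\ge c_\rho(t-1)\qquad\text{for all }x\in\partial S\cap B_\rho\text{ and }t\in(1,t_0).
\]
Consequently, locally uniformly in $x\in\partial S$, there is $c'>0$ such that for all small $s>0$
\[
B_{c's}(x+sx)\subset S\qquad\text{and}\qquad B_{c's}(x-sx)\cap S=\emptyset .
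\]
This two-sided cone condition shows that, near each of its points $\bar x$, the set $\partial S$ is a Lipschitz graph in the direction $\bar x$. The graphing function minimizes a $C^{2,1}$ integrand which is uniformly convex on bounded sets of gradients. It is therefore $C^2$, by the De Giorgi--Nash and Schauder estimates. The cone condition also shows that rays from the origin meet $\partial S$ transversally and at most once, and that $\overline S\subset\cone$.

\medskip
\textbf{Step 4.} The dilations fill the cone.

As $t\downarrow0$, the sets $tS$ increase to a cone contained in $\cone$. By (M3) this cone is a minimizer with the origin on its boundary. By Theorem~\ref{thm:main}(ii), it coincides with $\cone$ up to a null set. The convergence of the boundaries in (M3) then shows that every $x\in\cone$ belongs to $tS$ for small $t$. Hence every ray in $\cone$ meets $S$. Since it starts outside $\overline S$, it meets $\partial S$.
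\end{proof}

\end{document}
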